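\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\JS}{\mathcal Z}
\newcommand{\LS}{\mathcal S}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[Classifiable $C^*$-algebras and semiprojectivity]
{Unital classifiable $C^*$-algebras are inductive limits of
semiprojective $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46L05; 46L35; 46L80; 19K35}

\keywords{$C^*$-algebra, semiprojectivity, asymptotic morphism,
shape theory, E-theory, Jiang--Su algebra}


\begin{abstract}
Let $A$ be a simple, separable, nuclear, $\JS$-stable
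$C^*$-algebra satisfying the UCT, and suppose that $A$ is unital or
stable. We show that $A$ is an inductive limit of semiprojective
$C^*$-algebras, which answers a question of Blackadar for this
class. The same holds for all $\JS$-stable AH algebras. It also holds
for all stable homotopy symmetric $C^*$-algebras satisfying the UCT;
Thiel had proved this for the nuclear ones with torsion-free $K_0$.
To deal with torsion we replace Moore spaces by a unital version
of the Cuntz algebra $qM_n$, which is semiprojective and stably
asymptotically equivalent to them.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\LS$ be the class of $C^*$-algebras that are inductive limits
of sequences of separable semiprojective $C^*$-algebras. A compact
metric space is an inverse limit of polyhedra, and Blackadar
\cite{Bla} asked whether, likewise, every separable $C^*$-algebra
lies in $\LS$. It is known that $\LS$ contains the limits of
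one-dimensional noncommutative CW complexes \cite{ELP} and the
Kirchberg algebras satisfying the UCT \cite{End2}; a longer list of
examples is given in \cite{CS}. The work closest to ours is due to
Thiel \cite{Thi}. He proved that $\LS$ is closed under shape
equivalence, and deduced that $A\otimes\K\in\LS$ whenever $A$ is
nuclear, homotopy symmetric, satisfies the UCT and has torsion-free
$K_0$-group.

Torsion in $K_0$ is also the obstacle for simple algebras. Call a
$C^*$-algebra {\it classifiable} if it is simple, separable and
nuclear, satisfies the UCT and absorbs the Jiang--Su algebra $\JS$.
A one-dimensional noncommutative CW complex has torsion-free $K_0$.
For this reason the models of stably finite classifiable algebras
contain cells of dimension at least two, and building blocks with
such cells are not semiprojective. Our main result (Theorem
\ref{main}) is that, nevertheless, every unital or stable
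classifiable $C^*$-algebra belongs to $\LS$.

The idea comes from Shulman's theorem \cite{Shu} that
$S^2A\otimes\K$ and $qA\otimes\K$ are asymptotically equivalent,
where $qA\subset A\ast A$ is the algebra of Cuntz \cite{Cun}. For
$A=\C$ it says that, stably and up to asymptotic homotopy, a
two-dimensional cell can be exchanged for an ideal in a free
product, and this ideal is semiprojective (see \cite{Lor}). We make
the same exchange for a two-dimensional Moore space, using the
kernel of the folding map on the unital free product of two copies
of $M_n$. As a first consequence, both nuclearity and the condition
on $K_0$ can be removed from Thiel's theorem (Theorem
\ref{stable}). The exchange takes place in large matrix algebras,
for which a unital algebra has no room. We create the room inside
$\JS$ by an argument with the Lusternik--Schnirelmann category.

The method applies also to algebras that are not simple: $\LS$
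contains all $\JS$-stable AH algebras (Corollary \ref{AH}) and the
suspensions of all $\JS$-stable algebras satisfying the UCT
(Corollary \ref{susp}). We do not settle Blackadar's question for
arbitrary separable $C^*$-algebras. The proofs use both the UCT and
absorption of $\K$ or $\JS$, and a classifiable algebra that is
neither unital nor stable is covered by Theorem \ref{main} only up
to stable isomorphism.

Section 1 recalls the facts we use and turns Thiel's closure theorem
into a criterion for a $C^*$-algebra to lie in $\LS$. In Section 2
we construct the substitute for a Moore space and treat stable
algebras. In Section 3 we pass from $\K$ to $\JS$ and prove the main
theorem and its corollaries.

\section{Background on semiprojectivity and shape}

From now on $C^*$-algebras are separable and inductive systems are
sequences. The word {\it homomorphism} means $*$-homomorphism, and
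$\sim$ denotes homotopy of homomorphisms. We write $A^+$ for $A$
with a new unit adjoined.

A homomorphism $\sigma:S\to A$ is {\it semiprojective} if, for
every increasing sequence of ideals $J_k$ in a $C^*$-algebra $D$
and every homomorphism $\phi:A\to D/\overline{\bigcup J_k}$, the map
$\phi\sigma$ lifts to a homomorphism into some $D/J_k$. In that
case $\psi\sigma$ is semiprojective for every homomorphism $\psi$
defined on $A$. The algebra $A$ is semiprojective if $\id_A$ is.
The following four facts are in \cite[Sections 2--4]{Bla}.

\begin{itemize}
\item[(S1)] Every $A$ is the limit of a {\it shape system}, by
which we mean an inductive system $(A_k,\gamma_{l,k})$ with
surjective semiprojective connecting maps. We write $\gamma_k$ for
the canonical map $A_k\to A$.

\item[(S2)] Let $\sigma:S\to A$ be semiprojective and let
$D=\varinjlim D_m$. For every $\phi:A\to D$, the map $\phi\sigma$
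is homotopic to a homomorphism that factors through some $D_m$. If
$\phi_0,\phi_1:A\to D_m$ become homotopic in $D$, then
$\phi_0\sigma$ and $\phi_1\sigma$ become homotopic in some $D_l$.

\item[(S3)] If $\sigma:S\to A$ is semiprojective and homomorphisms
$\phi_j:A\to D$ converge pointwise to $\phi$, then
$\phi_j\sigma\sim\phi\sigma$ for large $j$.

\item[(S4)] Finite-dimensional algebras and $C[0,1]$ are
semiprojective. If $A$ is semiprojective, so is $A^+$. The class of
unital semiprojective algebras is closed under finite direct sums,
matrix algebras, full corners and unital full free products of two
algebras.
\end{itemize}

We also need a theorem of Enders \cite{End1}.

\begin{itemize}
\item[(S5)] A $C^*$-subalgebra of finite codimension in a
semiprojective algebra is semiprojective.
\end{itemize}

By (S4) and (S5), semiprojectivity passes to matrix algebras, to
finite direct sums and to pullbacks over finite-dimensional
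algebras, whether or not the algebras are unital.

Two $C^*$-algebras are {\it shape equivalent} if they are limits of
inductive systems with semiprojective connecting maps which can be
intertwined up to homotopy. They are {\it asymptotically
equivalent} if they are isomorphic in the category of homotopy
classes of asymptotic morphisms.

\begin{itemize}
\item[(S6)] Asymptotically equivalent algebras are shape equivalent
(Dadarlat \cite{Dad}). An algebra that is shape equivalent to a
member of $\LS$ belongs to $\LS$ (Thiel \cite{Thi}).
\end{itemize}

Let us call a homomorphism {\it factorable} if it is homotopic to
one that factors through a semiprojective $C^*$-algebra. We call
$\phi:A\to D$ {\it admissible} if $\phi\sigma$ is factorable for
every semiprojective $\sigma:S\to A$. Factorable homomorphisms are
admissible. Both properties are preserved by composition, on either
side, with arbitrary homomorphisms. By (S3), a pointwise limit of
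admissible homomorphisms is admissible.

If $(A_k)$ is a shape system for $A$, then each $\gamma_k$ is
semiprojective, and each semiprojective $\sigma:S\to A$ lifts to
some $A_k$ by definition. So it is enough to test admissibility on
the maps $\sigma=\gamma_k$.

The next lemma is a convenient reformulation of the results of
\cite{Thi}.

\begin{lemma}\label{crit}
Let $D=\varinjlim(D_m,\delta_{l,m})$, with canonical maps
$\delta_m:D_m\to D$.
\begin{itemize}
\item[(i)] If $\phi:D\to E$ is a homomorphism and every
$\phi\delta_m$ is admissible, then $\phi$ is admissible.
\item[(ii)] Let $\phi:A\to D_1$ be a homomorphism such that
$\delta_1\phi$ is admissible, and let $\sigma:S\to A$ be
semiprojective. Then $\delta_{m,1}\phi\sigma$ is factorable for
some $m$.
\item[(iii)] A $C^*$-algebra belongs to $\LS$ if and only if its
identity map is admissible. The class $\LS$ is closed under
inductive limits.
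\end{itemize}
\end{lemma}

{\bf Proof.} (i) Let $(S_k,\gamma_{l,k})$ be a shape system for $D$
and fix $k$. By (S2), $\gamma_{k+1}\sim\delta_m\psi$ for some $m$
and some $\psi:S_{k+1}\to D_m$. The map $\psi\gamma_{k+1,k}$ is
semiprojective, so
$\phi\gamma_k\sim(\phi\delta_m)(\psi\gamma_{k+1,k})$ is factorable.

(ii) We may assume that $\sigma=\gamma_k$ for a shape system
$(A_k)$ of $A$. There are a semiprojective algebra $B$ and
homomorphisms $\alpha:A_{k+1}\to B$ and $\beta:B\to D$ with
$\delta_1\phi\gamma_{k+1}\sim\beta\alpha$. By (S2),
$\beta\sim\delta_l\beta'$ for some $\beta':B\to D_l$. Thus
$\delta_{l,1}\phi\gamma_{k+1}$ and $\beta'\alpha$ become homotopic
in $D$. The second part of (S2), applied to $\gamma_{k+1,k}$, gives
$m\ge l$ with
$$\delta_{m,1}\phi\gamma_k\sim
\delta_{m,l}\,\beta'\alpha\,\gamma_{k+1,k}.$$
The right-hand side factors through $B$.

(iii) If all $D_m$ are semiprojective, then all $\delta_m$ are
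factorable, and $\id_D$ is admissible by (i).

Conversely, let $\id_D$ be admissible and let $(S_k,\gamma_{l,k})$
be a shape system for $D$. Apply (ii) to the system
$(S_m)_{m>k}$, with $\phi=\id_{S_{k+1}}$ and
$\sigma=\gamma_{k+1,k}$. It shows that $\gamma_{m,k}$ is factorable
for some $m>k$. After passing to a subsequence, we have
semiprojective algebras $B_k$ and homomorphisms
$\alpha_k:S_k\to B_k$, $\beta_k:B_k\to S_{k+1}$ with
$\beta_k\alpha_k\sim\gamma_{k+1,k}$. These maps intertwine the
systems $(S_k,\gamma_{k+1,k})$ and $(B_k,\alpha_{k+1}\beta_k)$ up
to homotopy. Hence $D$ is shape equivalent to $\varinjlim B_k$, and
$D\in\LS$ by (S6).

Finally, if all $D_m$ lie in $\LS$, then all
$\delta_m=\delta_m\id_{D_m}$ are admissible. So $\id_D$ is
admissible by (i), and $D\in\LS$. \qed

\medskip

In particular, if $A\in\LS$ then $A\otimes\K=\varinjlim M_m(A)$
lies in $\LS$.

\section{Constructing a semiprojective substitute for a Moore space}

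We say that a $C^*$-algebra {\it satisfies the UCT} if it is
$KK$-equivalent to a commutative one; it need not be nuclear. This
class has the two-out-of-three property for semisplit extensions,
and two of its members with isomorphic graded $K$-groups are
$KK$-equivalent \cite{RS}.

An algebra $A$ is {\it homotopy symmetric} if the class of the
identity has an additive inverse in the monoid
$[[A\otimes\K,A\otimes\K]]$ of homotopy classes of asymptotic
morphisms. Suspensions are homotopy symmetric. The property passes
to finite direct sums, and from $A$ to $A\otimes_{\max}B$ for any
$B$. We use two further results.

\begin{itemize}
\item[(H1)] If $A$ is homotopy symmetric, then suspension is a
bijection from $[[A\otimes\K,B\otimes\K]]$ onto $E(A,B)$ for every
$B$ (Dadarlat and Loring \cite{DL}).

\item[(H2)] A nuclear algebra is homotopy symmetric if its
primitive ideal space has no non-empty compact open subset. This is
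the case if the algebra embeds in a contractible one (Dadarlat and
Pennig \cite{DP}, Gabe \cite{Gab}).
\end{itemize}

The following statement contains the theorem of \cite{Shu}, which
is the case of the pair $qA$, $S^2A$.

\begin{lemma}\label{exchange}
Let $A$ and $B$ be homotopy symmetric and $KK$-equivalent. Then
$A\otimes\K$ and $B\otimes\K$ are asymptotically equivalent. If one
of them lies in $\LS$, so does the other.
\end{lemma}

{\bf Proof.} A $KK$-equivalence gives mutually inverse elements of
$E(A,B)$ and $E(B,A)$. By (H1) they are the suspensions of
asymptotic morphisms $f$ and $g$ between $A\otimes\K$ and
$B\otimes\K$. Suspension respects composition, so the injectivity
in (H1) shows that $g\circ f$ and $f\circ g$ are homotopic to the
identity maps. The last assertion is (S6). \qed

\medskip

Let $n\ge2$. Denote by $Q_n=M_n\ast_{\C}M_n$ the unital full free
product, and by $i_1,i_2:M_n\to Q_n$ the two unital embeddings. Let
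$\pi:Q_n\to M_n$ be the homomorphism with $\pi i_1=\pi i_2=\id$,
and put
$$q_n=\ker\pi.$$
The only difference from Cuntz's definition of $qM_n$ is that the
two units have been identified. This is what produces torsion.

\begin{prop}\label{qn}
The algebra $q_n$ is semiprojective and homotopy symmetric, and it
satisfies the UCT. Moreover $K_0(q_n)\cong\Z/n$ and $K_1(q_n)=0$.
\end{prop}

{\bf Proof.} The algebra $Q_n$ is semiprojective by (S4), and $q_n$
has finite codimension in it. So $q_n$ is semiprojective by (S5).

For homotopy symmetry we use Cuntz's rotation \cite{Cun}. Let
$\nu$ be the automorphism of $Q_n$ that interchanges $i_1$ and
$i_2$. It preserves $q_n$. For $t\in[0,\pi/2]$ let $R_t\in M_2(\C)$
be the rotation through the angle $t$. By the universal property of
$Q_n$ there is a continuous path of unital homomorphisms
$h_t:Q_n\to M_2(Q_n)$ with
$$h_t(i_1(x))=\begin{pmatrix}i_1(x)&0\\0&i_2(x)\end{pmatrix},\qquad
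h_t(i_2(x))=R_t\begin{pmatrix}i_2(x)&0\\0&i_1(x)\end{pmatrix}R_t^*.$$
If we apply $\pi$ to the entries, both matrices become $x\oplus x$.
Hence $(\id_{M_2}\otimes\pi)h_t=\pi\oplus\pi$, and $h_t$ maps $q_n$
into $M_2(q_n)$. We have $h_0=\id\oplus\nu$. At $t=\pi/2$ the two
matrices coincide, so $h_{\pi/2}$ factors through $\pi$ and
vanishes on $q_n$. Thus the restriction of $\nu$ is an additive
inverse of $\id_{q_n}$.

By the theorem of Germain \cite{Ger} (see also \cite{Tho}), the
suspension $SQ_n$ is $KK$-equivalent to the mapping cone of the
unital embedding $\C\to M_n\oplus M_n$. It follows that $Q_n$
satisfies the UCT and that
$$K_0(Q_n)\cong\Z^2/\Z(n,n)\cong\Z\oplus\Z/n,\qquad K_1(Q_n)=0.$$
The extension $0\to q_n\to Q_n\to M_n\to0$ is split by $i_1$. This
gives the UCT for $q_n$ and the stated $K$-groups. \qed

\medskip

Let $W_n$ be the Moore space obtained by attaching a disc to a
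circle by a map of degree $n$, and let $w\in W_n$. The algebra
$C_0(W_n\setminus\{w\})$ has the same $K$-groups as $q_n$, and it
is homotopy symmetric by (H2). By Lemma \ref{exchange}, the
algebras $C_0(W_n\setminus\{w\})\otimes\K$ and $q_n\otimes\K$ are
asymptotically equivalent. This is the analogue modulo $n$ of the
equivalence between $S^2\C\otimes\K$ and $q\C\otimes\K$.

The proof of the next theorem follows the scheme of \cite{Thi}, with
$q_n$ as the new building block.

\begin{theorem}\label{stable}
If $A$ is homotopy symmetric and satisfies the UCT, then
$A\otimes\K\in\LS$.
\end{theorem}

{\bf Proof.} Suppose first that $K_*(A)$ is finitely generated.
Consider the algebras $C_0(0,1)$ and
\begin{align*}
q\C&\cong\{f\in C_0((0,1],M_2): f(1)\text{ is diagonal}\},\\
I_n&=\{f\in C_0((0,1],M_n): f(1)\in\C1\}.
\end{align*}
Their pairs of groups $(K_0,K_1)$ are $(0,\Z)$, $(\Z,0)$ and
$(0,\Z/n)$ respectively. Each of them has finite codimension in
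some $C([0,1],M_k)$, and so is semiprojective. Each is of type I and
is contained in a cone, so it satisfies the UCT and is homotopy
symmetric by (H2).

Together with Proposition \ref{qn}, this shows that some finite
direct sum $B$ of these algebras and of algebras $q_n$ has the same
$K$-groups as $A$. Then $B$ is semiprojective, homotopy symmetric
and $KK$-equivalent to $A$. Since $B\otimes\K\in\LS$, Lemma
\ref{exchange} gives $A\otimes\K\in\LS$.

In general $A$ is $KK$-equivalent to $S^2C_0(Y)$ for some second
countable locally compact space $Y$. The one-point compactification
of $Y$ is an inverse limit of finite complexes $Y_k$. If $y_k$ is
the image in $Y_k$ of the point at infinity, then
$$S^2C_0(Y)\otimes\K=\varinjlim S^2C_0(Y_k\setminus\{y_k\})\otimes\K.$$
The terms on the right lie in $\LS$ by the first part of the proof,
and so does their limit by Lemma \ref{crit}(iii). Another
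application of Lemma \ref{exchange} gives $A\otimes\K\in\LS$. \qed

\begin{cor}\label{qA}
If $A$ satisfies the UCT, then $SA\otimes\K$ and $qA\otimes\K$
belong to $\LS$.
\end{cor}

{\bf Proof.} Theorem \ref{stable} applies to $SA$ and to $S^2A$.
The algebra $qA\otimes\K$ is asymptotically equivalent to
$S^2A\otimes\K$ by \cite{Shu}, so (S6) applies to it. \qed

\section{Proof of the main theorem}

For a $C^*$-algebra $A$ we write
$$\iota_A:A\to A\otimes\JS,\quad a\mapsto a\otimes1,\qquad\qquad
\kappa_m:A\to M_m(A),\quad a\mapsto a\otimes e_{11}.$$
We shall show that $\iota_A$ is admissible for the building blocks
$A$ of classifiable algebras. This suffices because of the
following observation.

\begin{lemma}\label{absorb}
\begin{itemize}
\item[(i)] If $D=\varinjlim D_m$ and every $\iota_{D_m}$ is
admissible, then $\iota_D$ is admissible.
\item[(ii)] If $D\cong D\otimes\JS$ and $\iota_D$ is admissible,
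then $D\in\LS$.
\end{itemize}
\end{lemma}

{\bf Proof.} (i) We have
$\iota_D\delta_m=(\delta_m\otimes\id_{\JS})\iota_{D_m}$, so Lemma
\ref{crit}(i) applies.

(ii) By \cite[Theorem 2.2]{TW}, $\iota_D$ is a pointwise limit of
isomorphisms $\Phi_j:D\to D\otimes\JS$. The homomorphisms
$\Phi_j^{-1}\iota_D$ are admissible and converge pointwise to
$\id_D$. Hence $\id_D$ is admissible, and Lemma \ref{crit}(iii)
applies. \qed

\subsection{Making room inside $\JS$}

For a tracial state $\rho$ on $D$ and a positive matrix $a$ over
$D$, put
$$d_\rho(a)=\lim_{k\to\infty}(\rho\otimes\mathrm{Tr})(a^{1/k}).$$
We use two results of R{\o}rdam.

\begin{itemize}
\item[(Z1)] There is a unital embedding $C[0,1]\subset\JS$ on which
the unique tracial state $\tau$ of $\JS$ is given by Lebesgue
measure \cite[Theorem 2.1]{Ror04}.

\item[(Z2)] Let $D$ be unital, exact and $\JS$-stable. Let
$a\in M_l(D)$ and $c\in D$ be positive, with $c$ full, and suppose
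that $d_\rho(a)\le\frac12d_\rho(c)$ for all tracial states $\rho$.
Then for every $\varepsilon>0$ there is a row $y\in M_{1,l}(D)$
with entries in $\overline{cD}$ such that $y^*y=(a-\varepsilon)_+$.
\end{itemize}

Statement (Z2) is strict comparison. It combines
\cite[Theorem 4.5 and Proposition 3.2]{Ror04}, the fact that
quasitraces on exact algebras are traces \cite{Haa}, and
\cite[Proposition 2.4]{Ror92}.

In this subsection $X$ is a connected finite CW complex, $x_0$ is a
vertex of $X$, and $J=C_0(X\setminus\{x_0\})$. By a {\it
deformation} we mean a map $X\to X$ that fixes $x_0$ and is
homotopic to $\id_X$ through maps fixing $x_0$. A composition of
deformations is a deformation.

\begin{lemma}\label{LS}
For every $\eta>0$ there are deformations $g_1,\dots,g_N$ such
that, for each $x\in X$, we have $g_i(x)=x_0$ for at least
$(1-\eta)N$ indices $i$.
\end{lemma}

{\bf Proof.} Let $d=\dim X$. We begin with Whitehead's form of the
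bound for the Lusternik--Schnirelmann category by the dimension
\cite[Chapter X]{Whi}. Let $T\subset X^{d+1}$ be the set of tuples
with at least one coordinate equal to $x_0$. The pair
$(X^{d+1},T)$ is the product of $d+1$ copies of the $0$-connected
CW pair $(X,x_0)$, so it is $d$-connected. Therefore the diagonal
map $X\to X^{d+1}$ is homotopic, relative to $x_0$, to a map
$(f_0,\dots,f_d)$ with values in $T$. In other words,
$f_0,\dots,f_d$ are deformations, and each point is sent to $x_0$
by at least one of them.

Now let $g_1,\dots,g_N$, where $N=(d+1)^k$, be the compositions
$f_{w_k}\circ\dots\circ f_{w_1}$ with $w\in\{0,\dots,d\}^k$. Fix
$x\in X$ and choose the letters $w_1,w_2,\dots$ one after another.
At each step at most $d$ choices keep the image of $x$ away from
$x_0$, and once the image is $x_0$ it stays there. So
$g_i(x)\ne x_0$ for at most $d^k$ indices. It remains to take $k$
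with $(d/(d+1))^k\le\eta$. \qed

\begin{lemma}\label{room}
For every $m$ there is a homomorphism
$\beta:M_m(J)\to J\otimes\JS$ such that $\beta\kappa_m\sim\iota_J$.
\end{lemma}

{\bf Proof.} We may assume that $m\ge2$. We first deform $\iota_J$
to a homomorphism with small support, and then place $m-1$ further
copies of it in the complement of that support.

Put $\eta=1/(4m)$ and take $g_1,\dots,g_N$ from Lemma \ref{LS}.
Since $x_0$ has a neighbourhood that contracts to it, there is a
deformation $r$ that sends an open neighbourhood $V$ of $x_0$ to
$x_0$. Let $V'$ be an open neighbourhood of $x_0$ with
$\overline{V'}\subset V$. Choose open intervals $O_1,\dots,O_N$
whose closures are disjoint and contained in $(0,1)$, and open
intervals $O_i'$ of length $(1-\eta)/N$ with
$\overline{O_i'}\subset O_i$. Consider the open subsets
$$\Omega=\bigcup_{i=1}^N g_i^{-1}(V)\times O_i,\qquad
\Omega'=\bigcup_{i=1}^N g_i^{-1}(V')\times O_i'$$
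of $X\times[0,1]$. Then $\overline{\Omega'}\subset\Omega$, and for
every $x\in X$ the set $\{s:(x,s)\in\Omega'\}$ has Lebesgue measure
at least
\begin{equation}\label{slice}
(1-\eta)N\cdot\frac{1-\eta}{N}\ge1-2\eta.
\end{equation}

Each $r\circ g_i$ is a deformation. By concatenating homotopies we
obtain a continuous path $(G_s)_{s\in[0,1]}$ of maps $X\to X$
fixing $x_0$, with $G_0=\id_X$ and $G_s=r\circ g_i$ for $s\in O_i$.
By (Z1) we regard $C(X\times[0,1])$ as a subalgebra of
$D=C(X)\otimes\JS$. Define homomorphisms
$\phi_t:J\to J\otimes C[0,1]\subset J\otimes\JS$ by
$$\phi_t(h)(x,s)=h(G_{ts}(x)),\qquad t\in[0,1].$$
They form a homotopy from $\phi_0=\iota_J$ to $\phi=\phi_1$. Every
function in $\phi(J)$ vanishes on $\Omega$.

Choose $a,c\in C(X\times[0,1])$ with values in $[0,1]$ such that
$a=0$ on $\Omega'$, $a=1$ outside $\Omega$, and
$\{c>0\}=\Omega'$. Then $ac=0$. The element $c$ is full in $D$,
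because it is non-zero over every point of $X$ and $\JS$ is simple.
Each tracial state $\rho$ of $D$ has the form $\mu\otimes\tau$ for
a probability measure $\mu$ on $X$. So (\ref{slice}) gives
$d_\rho(c)\ge1-2\eta$ and $d_\rho(a)\le2\eta$, whence
$$d_\rho(a\otimes1_{m-1})\le\frac{m-1}{2m}\le
\frac12\Bigl(1-\frac1{2m}\Bigr)\le\frac12\,d_\rho(c).$$

Put $b=(2a-1)_+$. Apply (Z2) with $\varepsilon=1/2$ and multiply
the resulting row by $\sqrt2$. We get
$y_2,\dots,y_m\in\overline{cD}$ with $y_i^*y_j=\delta_{ij}b$. Put
$y_1=b^{1/2}$. Since $bc=0$, the relation $y_i^*y_j=\delta_{ij}b$
holds for all $1\le i,j\le m$. Since $b=1$ outside $\Omega$, we
have $b^{1/2}\phi(h)=\phi(h)=\phi(h)b^{1/2}$ for $h\in J$. It
follows that
$$\beta\bigl((h_{ij})\bigr)=\sum_{i,j=1}^m y_i\,\phi(h_{ij})\,y_j^*$$
defines a homomorphism $\beta:M_m(J)\to D$. Its values lie in the
ideal $J\otimes\JS$, and $\beta\kappa_m=\phi\sim\iota_J$. \qed

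\begin{prop}\label{ideal}
If $A$ satisfies the UCT, then $\iota_{J\otimes A}$ is admissible.
In particular $\iota_J$ is admissible.
\end{prop}

{\bf Proof.} A compact open subset of $X\setminus\{x_0\}$ is open
and closed in $X$, hence empty. So $J$ is homotopy symmetric by
(H2). Therefore $J\otimes A$ is homotopy symmetric, and it
satisfies the UCT. By Theorem \ref{stable} and Lemma
\ref{crit}(iii), every homomorphism into
$J\otimes A\otimes\K=\varinjlim M_m(J\otimes A)$ is admissible.

Let $\sigma:S\to J\otimes A$ be semiprojective. By Lemma
\ref{crit}(ii), $\kappa_m\sigma$ is factorable for some $m$. Tensor
the homomorphism and the homotopy of Lemma \ref{room} with $\id_A$.
This gives $\beta:M_m(J\otimes A)\to J\otimes A\otimes\JS$ with
$\beta\kappa_m\sim\iota_{J\otimes A}$. Hence
$\iota_{J\otimes A}\,\sigma\sim\beta\kappa_m\sigma$ is factorable.
\qed

\subsection{The map $\iota_A$ for a building block}

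Let $X_1,\dots,X_l$ be connected finite CW complexes with chosen
vertices $x_1,\dots,x_l$, and let $P_i\in M_k(C(X_i))$ be non-zero
projections. Some of the $X_i$ may be single points. Put
\begin{equation}\label{F}
F=\bigoplus_{i=1}^l P_iM_k(C(X_i))P_i,\qquad
\hat F=\bigoplus_{i=1}^l P_i(x_i)M_kP_i(x_i),
\end{equation}
and let $\ev:F\to\hat F$ be evaluation at the chosen vertices. By a
{\it block} we mean a pullback
$$A=\{(c,f)\in C\oplus F:\ \omega(c)=\ev(f)\},$$
where $C$ is a semiprojective $C^*$-algebra and
$\omega:C\to\hat F$ is a homomorphism. Neither $C$ nor $\omega$ has
to be unital.

\begin{prop}\label{block}
If $A$ is a block, then $\iota_A$ is admissible.
\end{prop}

{\bf Proof.} We write out the case $l=1$. For general $l$ the same
constructions are carried out in each summand of $F$, with a common
index $n$, and $F_n$ and $F'$ below are replaced by the
corresponding direct sums.

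So let $F=PM_k(C(X))P$, with base vertex $x_0$. Put
$J=C_0(X\setminus\{x_0\})$ and $p=P(x_0)$, so that $C(X)=J^+$ and
$\hat F=pM_kp$. For any $C^*$-algebra $I$, let
$\chi:M_k(I^+)\to M_k$ be the map that takes the scalar part. For a
homomorphism $\psi:I\to I'$, let
$\psi^\sharp:M_k(I^+)\to M_k(I'^+)$ be the induced unital
homomorphism. Note that $\chi\psi^\sharp=\chi$.

\medskip

{\it Step 1: an inductive system for $A$.} Let $(J_n,\gamma_{n',n})$
be a shape system for $J$. For large $n$, the projection $P$ lifts
to projections $P_n\in M_k(J_n^+)$ that are compatible with the
connecting maps. They satisfy $\chi(P_n)=p$. As $X$ is connected,
$P$ is full, so $\sum_j z_j^*Pz_j=1$ for finitely many
$z_j\in M_k(C(X))$. If we lift the $z_j$, the corresponding sum in
$M_k(J_n^+)$ is invertible for large $n$. After discarding finitely
many terms, we may therefore assume that every $P_n$ is defined and
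full. Put
$$F_n=P_nM_k(J_n^+)P_n,\qquad
A_n=\{(c,f)\in C\oplus F_n:\ \omega(c)=\chi(f)\}.$$
Then $C\oplus F=\varinjlim(C\oplus F_n)$, the canonical maps are
surjective, and $A_n$ is the preimage of $A$. Hence
$A=\varinjlim A_n$. By Lemma \ref{crit}(i) it is enough to show, for
each $n$, that the composition
\begin{equation}\label{goal}
A_n\longrightarrow A\stackrel{\iota_A}{\longrightarrow}A\otimes\JS
\end{equation}
is factorable.

\medskip

{\it Step 2: a semiprojective algebra.} The map $\gamma_n:J_n\to J$
is semiprojective. By Proposition \ref{ideal} there are a
semiprojective algebra $I$, homomorphisms $\alpha:J_n\to I$ and
$\beta:I\to J\otimes\JS$, and a homotopy
$\theta_t:J_n\to J\otimes\JS$ with
$$\theta_0=\iota_J\gamma_n,\qquad \theta_1=\beta\alpha.$$
The projection $P'=\alpha^\sharp(P_n)$ is full in $M_k(I^+)$,
because $P_n$ is full and $\alpha^\sharp$ is unital. By (S4) the
corner $F'=P'M_k(I^+)P'$ is semiprojective. Since $\chi(P')=p$, we
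can form the pullback
$$B=\{(c,f)\in C\oplus F':\ \omega(c)=\chi(f)\}$$
over $\hat F$. It is semiprojective by (S5).

\medskip

{\it Step 3: the homotopy.} The projections
$e_t=\theta_t^\sharp(P_n)$ form a continuous path in
$M_k((J\otimes\JS)^+)$, and $\chi(e_t)=p$ for all $t$. There is a
continuous path of unitaries $u_t\in M_k((J\otimes\JS)^+)$ with
\begin{equation}\label{unitaries}
u_0=1,\qquad \chi(u_t)=1,\qquad u_te_tu_t^*=e_0.
\end{equation}
Indeed, for $t$ close to $s$ the element $e_se_t+(1-e_s)(1-e_t)$ is
invertible and has scalar part $1$. The unitary in its polar
decomposition has scalar part $1$ and conjugates $e_t$ to $e_s$.
Multiplying such unitaries along a fine partition of $[0,1]$ gives
$u_t$.

Identify $(J\otimes\JS)^+$ with the subalgebra $J\otimes\JS+\C1$ of
$C(X)\otimes\JS$. Then $e_0=P\otimes1$. Each element $g$ of the
corner $e_0M_k((J\otimes\JS)^+)e_0$ lies in $F\otimes\JS$ and
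satisfies $(\ev\otimes\id)(g)=\chi(g)\otimes1$. Since $\JS$ is
nuclear and $\ev$ is surjective, we also have
$$A\otimes\JS=\{(c,g)\in(C\otimes\JS)\oplus(F\otimes\JS):\
(\omega\otimes\id)(c)=(\ev\otimes\id)(g)\}.$$
In view of (\ref{unitaries}), the formula
$$\Theta_t(c,f)=\bigl(c\otimes1,\ u_t\,\theta_t^\sharp(f)\,u_t^*\bigr)$$
therefore defines a homotopy of homomorphisms
$A_n\to A\otimes\JS$. The map $\Theta_0$ is (\ref{goal}). The map
$\Theta_1$ is the composition of
\begin{align*}
A_n&\to B, & (c,f)&\mapsto\bigl(c,\ \alpha^\sharp(f)\bigr),\\
B&\to A\otimes\JS, &
(c,f)&\mapsto\bigl(c\otimes1,\ u_1\,\beta^\sharp(f)\,u_1^*\bigr).
\end{align*}
The second of these is well defined because $\beta^\sharp(P')=e_1$.
Thus (\ref{goal}) is factorable. \qed

\subsection{Main result}

\begin{theorem}\label{limits}
Every $\JS$-stable inductive limit of blocks belongs to $\LS$.
\end{theorem}

{\bf Proof.} Combine Proposition \ref{block} with the two parts of
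Lemma \ref{absorb}. \qed

\medskip

Stably finite classifiable algebras are determined by their Elliott
invariants; see \cite{GLN,EGLN,TWW,CETWW} for the unital case and
\cite{GL3,GL4,CE} for the non-unital one. Models for all invariants
were constructed by Elliott \cite{Ell}, and in the form needed here
in \cite[Section 13]{GLN} and \cite{GL3}; the constructions are also
described in \cite{Li}. We use only the following consequence of
these results.

\begin{itemize}
\item[(M)] Let $D$ be a stably finite classifiable algebra which is
either unital, or stably projectionless with continuous scale. Then
$D$ is an inductive limit of algebras of the form
\begin{equation}\label{model}
\{(g,f)\in C([0,1],E)\oplus F:\
g(0)=\beta_0(\ev f),\ g(1)=\beta_1(\ev f)\},
\end{equation}
where $E$ is finite-dimensional, $F$ and $\hat F$ are as in
(\ref{F}), and $\beta_0,\beta_1:\hat F\to E$ are homomorphisms.
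Every stably finite classifiable algebra is stably isomorphic to
such a $D$.
\end{itemize}

\begin{theorem}\label{main}
Let $A$ be a simple, separable, nuclear, $\JS$-stable
$C^*$-algebra satisfying the UCT. If $A$ is unital or stable, then
$A$ is an inductive limit of semiprojective $C^*$-algebras.
\end{theorem}

{\bf Proof.} By \cite{Ror04}, $A$ is either stably finite or purely
infinite.

Suppose that $A$ is stably finite. The algebra (\ref{model}) is the
block associated with
$$C=\{(g,b)\in C([0,1],E)\oplus\hat F:\
g(0)=\beta_0(b),\ g(1)=\beta_1(b)\}$$
and $\omega(g,b)=b$. Here $C$ is semiprojective by \cite{ELP}, or
by (S4) and (S5). So every algebra $D$ as in (M) lies in $\LS$ by
Theorem \ref{limits}. This covers the case where $A$ is unital. If
$A$ is stable, then $A\cong D\otimes\K$ for such a $D$, and again
$A\in\LS$.

The purely infinite case is known. A unital Kirchberg algebra
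satisfying the UCT is an inductive limit of such algebras with
finitely generated $K$-theory \cite[Proposition 8.4.13]{Ror02}, and
these are semiprojective by \cite{End2}. A stable Kirchberg algebra
is the stabilization of a unital one. \qed

\medskip

In the two corollaries below the algebras need not be simple.

\begin{cor}\label{AH}
Every $\JS$-stable AH algebra is an inductive limit of
semiprojective $C^*$-algebras. In particular this holds for
$C(X)\otimes U$, where $X$ is any compact metrizable space and $U$
is any infinite-dimensional UHF algebra.
\end{cor}

{\bf Proof.} An AH algebra is an inductive limit of algebras
$H=PM_k(C(X))P$ with $X$ compact and metrizable. Writing $X$ as an
inverse limit of finite complexes, we see that each $H$ is an
inductive limit of algebras $F$ as in (\ref{F}). Such an $F$ is a
block, with $C=\hat F$ and $\omega=\id$. Now use Proposition
\ref{block}, apply Lemma \ref{absorb}(i) twice, and conclude by
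Lemma \ref{absorb}(ii). \qed

\begin{cor}\label{susp}
If $A$ is $\JS$-stable and satisfies the UCT, then $SA$ is an
inductive limit of semiprojective $C^*$-algebras.
\end{cor}

{\bf Proof.} Proposition \ref{ideal}, with $X$ the circle, shows
that $\iota_{SA}$ is admissible. Since $SA$ is $\JS$-stable, Lemma
\ref{absorb}(ii) applies. \qed

\end{document}
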